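\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{{\mathcal G}}
\newcommand{\B}{{\mathcal B}}

\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Eigenfunction bounds for dispersing billiards]
{Logarithmic gains in eigenfunction bounds and in Weyl's law
for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a dispersing (Sinai) billiard of dimension $n$, with Dirichlet or
Neumann conditions, we bound eigenfunctions by
$C\lambda^{(n-1)/2}(\log\lambda)^{-1/2}$ and the remainder in the two
term Weyl law by $C\lambda^{n-1}/\log\lambda$. For an arbitrary smooth
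boundary we show that maximal growth of eigenfunctions requires a set of
loops of positive measure; Sogge and Zelditch had shown this for concave
boundaries. Grazing rays are handled by a directional pointwise bound,
obtained by localization and scaling.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$ with
smooth boundary, and let $e_j$ be a real orthonormal basis of Dirichlet,
or of Neumann, eigenfunctions:
\[
-\Delta e_j=\lambda_j^2e_j\,,\qquad
N(\lambda):=\#\{j:\lambda_j\le\lambda\}\,,\qquad
\Pi_I:={\bf 1}_I(\sqrt{-\Delta})\,.
\]
We call $M$ a {\em dispersing billiard} if it is obtained from a closed
manifold $M_0$ of nonpositive sectional curvature by removing the
interiors of finitely many disjoint smooth closed balls, whose lifts to
the universal cover are convex with positive definite second fundamental
form. For such $M$ we put $q_n=2(n+1)/(n-1)$ in the Dirichlet case. In
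the Neumann case we put $q_2=8$, $q_3=5$, and $q_n=4$ for $n\ge4$. Our
main result extends B\'erard's theorem to this setting.

\begin{mainthm}\label{thm1}
Let $M$ be a dispersing billiard and $q_n<q\le\infty$. Then for
$\lambda\ge2$
\begin{equation}\label{est:log}
\bigl\|\Pi_{[\lambda,\lambda+1/\log\lambda]}\bigr\|_{L^2\to L^q}
\le C\,\frac{\lambda^{\sigma(q)}}{\sqrt{\log\lambda}}\,,\qquad
\sigma(q)=n\Bigl(\frac12-\frac1q\Bigr)-\frac12\,.
\end{equation}
Moreover, with $\omega_k$ the volume of the unit ball in $\R^k$,
\begin{equation}\label{est:weyl}
N(\lambda)=\frac{\omega_n\Vol(M)}{(2\pi)^n}\,\lambda^n
\mp\frac{\omega_{n-1}\Vol(\partial M)}{4(2\pi)^{n-1}}\,\lambda^{n-1}
+O\Bigl(\frac{\lambda^{n-1}}{\log\lambda}\Bigr)\,,
\end{equation}
where the upper sign is taken in the Dirichlet case.
\end{mainthm}

In particular
$\|e_j\|_{L^\infty}\le C\lambda_j^{(n-1)/2}(\log\lambda_j)^{-1/2}$, up
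to and including the boundary. The basic example is a flat torus with
convex scatterers, and no finite horizon condition is needed. By
reflection, \eqref{est:log} also holds for a square with a disc removed
from its interior.

The estimate being improved is
\begin{equation}\label{est:unit}
\|\Pi_{[\lambda,\lambda+1]}\|_{L^2\to L^q}\le C\lambda^{\sigma(q)}\,.
\end{equation}
For $q=\infty$ it holds on every $M$, by work of Grieser \cite{Gr},
Sogge \cite{So} and Smith \cite{Sm}. Smith and Sogge proved it on every
$M$ for $q\ge8$, $q\ge5$, $q\ge4$ when $n=2$, $n=3$, $n\ge4$
respectively \cite{SS3}. They proved it for $q\ge2(n+1)/(n-1)$ when the
boundary is strictly concave and the condition is Dirichlet
\cite{SS1,SS2}. The only property of $q_n$ that we use is that
\eqref{est:unit} holds at $q=q_n$. We do not obtain a gain at that
exponent.

On closed manifolds of nonpositive curvature, \eqref{est:weyl} and the
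case $q=\infty$ of \eqref{est:log} are due to B\'erard \cite{Be}, and
\eqref{est:log} for $q>2(n+1)/(n-1)$ is due to Hassell and Tacy
\cite{HT}. Volovoy \cite{Vo} and Canzani and Galkowski \cite{CG1,CG2}
derive such gains on closed manifolds from quantitative bounds on the
measure of loops, and we follow that general plan. With a boundary, the
remainder $o(\lambda^{n-1})$ is the theorem of Ivrii \cite{Iv1} and
Melrose \cite{Me}. Ivrii \cite{Iv2} also has finer remainders, which are
conditional on quantitative hypotheses about the billiard flow. The best
pointwise bound that we know of for dispersing billiards is that of
Sogge and Zelditch \cite{SZ2}, who gain a factor $o(1)$ for the Cauchy
data of eigenfunctions.

The result of \cite{SZ2} extends the loop criterion of \cite{SZ1} to
concave boundaries. Our method extends it to all smooth boundaries. For
$y\in M$, let ${\mathcal L}_y\subset S_y^*M$ be the set of initial
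directions of generalized geodesics, in the sense of Melrose and
Sj\"ostrand \cite{MS}, which leave $y$ and return to $y$. At a boundary
point a direction is identified with its reflection.

\begin{mainthm}\label{thm2}
Let $M$ be any compact manifold with smooth boundary, and suppose that
${\mathcal L}_{y_0}$ has measure zero. For each $\kappa>0$ there are
$T>0$ and a neighborhood $U$ of $y_0$ such that, for all large
$\lambda$,
\[
\sup_{y\in U}\sum_{\lambda\le\lambda_j\le\lambda+1/T}e_j(y)^2
\le\kappa\,\lambda^{n-1}\,.
\]
If $K\subset M$ is compact and ${\mathcal L}_y$ has measure zero for
every $y\in K$, then
$\sup_K\bigl(|e_j|+\lambda_j^{-1}|\nabla e_j|\bigr)
=o(\lambda_j^{(n-1)/2})$.
\end{mainthm}

In \S 4 we apply this to analytic convex domains.

The obstacle to following waves for a time $\log\lambda$ is that a
reflection at angle $\theta$ expands by a factor $1/\theta$. The
derivatives of the flow are therefore unbounded, and at $\theta=0$ there
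is diffraction. We avoid describing waves near such rays. Smith and
Zworski \cite{SZw} obtain pointwise bounds for degenerate Schr\"odinger
operators by localizing a quasimode to a small ball and rescaling, until
a nondegenerate estimate applies. Here we localize to a ball of radius
$\lambda^{-1/2}$, on which the operator, reflected across the boundary,
has constant coefficients up to an acceptable error. This bounds the
contribution of {\em any} set of directions in terms of its measure
(Lemma \ref{lem:dir}).

Theorem \ref{thm1} is reduced to the kernel bound in Proposition
\ref{prop:long}. To prove it we discard the directions which nearly
graze, which nearly hit a given point, or for which the product of all
the reflection angles is small. One volume estimate shows that these
have small measure (Lemma \ref{lem:dyn}). On the remaining directions a
first order commutator argument is enough (Lemma \ref{lem:trans}).

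\section{Proof of Theorem \ref{thm1}}

Let $h=1/\lambda$ be small and put $P=-h^2\Delta-1$. Unmarked norms are
$L^2$ norms. In a fixed collar of $\partial M$ we use normal coordinates
$(x,z)$, where $x$ is the distance to the boundary. There $P$ has
principal symbol
\[
p=\xi^2+r(x,z,\zeta)\,,\qquad r=|\zeta|_x^2-1\,.
\]
Conditions involving $x$ or $\xi$ are understood to be imposed only in
the collar. For the semiclassical calculus we refer to \cite{Zw}.

For $y'\in M$ and $\psi\in C_c^\infty(\R)$ define a smooth function on
$M$ by
\[
v_\psi(t)=h^{\frac{n-1}2}\int\psi(t'-t)\,e^{it'/h}
\cos(t'\sqrt{-\Delta})\,\delta_{y'}\,dt'\,.
\]
Every $P^kv_\psi(t)$ satisfies the boundary condition, and integration
by parts gives
\begin{equation}\label{eqn:v}
\partial_tv_\psi=-v_{\psi'}\,,\qquad
Pv_\psi=2ih\,\partial_tv_\psi-h^2\partial_t^2v_\psi\,.
\end{equation}
We say that $\psi$ has {\em scale} $\ell$ if $\psi(\ell\,\cdot)$ lies in
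a fixed bounded subset of $C_c^\infty((0,1))$. Then $\ell\psi'$ has
scale $\ell$ as well. From \eqref{est:unit} with $q=\infty$ and
\eqref{eqn:v} we get
\begin{equation}\label{est:v}
\|P^kv_\psi(t)\|\le C_k(h/\ell)^k\,,\qquad k\ge0\,,\quad
h^{\frac12}\le\ell\le1\,.
\end{equation}
Theorem \ref{thm1} will follow from the next estimate.

\begin{proposition}\label{prop:long}
Let $M$ be a dispersing billiard and $0<t_0\le1$. There are $\beta,c>0$
such that, if $\psi$ has scale $1$ and $t_0\le s\le c\log(1/h)$, then
\[
|v_\psi(s)(y)|\le C\,h^{-\frac{n-1}2+\beta}\,,\qquad y,y'\in M\,.
\]
\end{proposition}

To deduce \eqref{est:log}, let $T=c\log\lambda$. Take an even Schwartz
function $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and
$\supp\hat\rho\subset(-1,1)$. As operators on $L^2$,
\begin{equation}\label{eqn:window}
\Pi_{[\lambda,\lambda+1/T]}\le
\frac1{\pi T}\int\hat\rho(t/T)\,e^{it\lambda}\cos(t\sqrt{-\Delta})\,dt\,.
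\end{equation}
Split $\hat\rho(t/T)$ into one piece supported in $|t|\le2$ and $O(T)$
pieces supported in unit intervals in $|t|\ge1$, all with bounded
derivatives. Each piece defines a spectral multiplier which is
$O(\langle\lambda-\lambda_j\rangle^{-\infty})$. By \eqref{est:unit} it
has norm $O(\lambda^{2\sigma(q)})$ from $L^{q'}$ to $L^q$, for
$q_n\le q\le\infty$. By the proposition, and complex conjugation when
$t<0$, every piece but the first has kernel $O(\lambda^{n-1-\beta})$.
Interpolation bounds its norm by
$C\lambda^{2\sigma(q)-\beta(1-q_n/q)}$. For $q>q_n$ the right side of
\eqref{eqn:window} thus has norm $O(\lambda^{2\sigma(q)}/T)$, which
gives \eqref{est:log}.

For \eqref{est:weyl}, choose instead $\rho$ even with
$\hat\rho\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and put
$\rho_T=T\rho(T\,\cdot)$. The case $q=\infty$ of \eqref{est:log} gives
\[
|N(\lambda)-N(\lambda-\mu)|\le C\lambda^{n-1}(|\mu|+1/T)\,,\qquad
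|\mu|\le\lambda/2\,.
\]
Hence $N(\lambda)-N*\rho_T(\lambda)=O(\lambda^{n-1}/T)$. We now use the
description of the wave trace near $t=0$ in \cite{Iv1,Me}. For $T_0$
small and fixed, $\rho_{T_0}*dN$ has a complete expansion in the powers
$\lambda^{n-1-k}$, $k\ge0$. Consequently $N*\rho_{T_0}$ equals the two
main terms of \eqref{est:weyl} up to $O(\lambda^{n-3/2})$. Finally,
modulo $O(\lambda^{-\infty})$,
\[
N*\rho_T(\lambda)-N*\rho_{T_0}(\lambda)=\frac1\pi\int
\frac{\hat\rho(t/T)-\hat\rho(t/T_0)}{it}\,e^{it\lambda}
\sum_j\cos(t\lambda_j)\,dt\,.
\]
The integrand is supported in $t_0\le|t|\le T$ for some $t_0>0$. The
proposition, integrated over $y=y'$, bounds the integral by
$CT\lambda^{n-1-\beta}$. This proves \eqref{est:weyl}.

\medskip

We prepare the proof of Proposition \ref{prop:long} with three lemmas.
The first one holds on any $M$.

Given $y\in M$, take coordinates $X$ centered at $y$ with
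$g^{jk}(0)=\delta^{jk}$, and let $\Xi$ be the dual variables. Near the
boundary we obtain $X$ from $(x,z)$ by a translation and a linear change
in $z$. If $w$ satisfies the boundary condition, we multiply it by a
fixed cutoff which equals $1$ near $y$ and is independent of $x$ near
$x=0$. We then extend it across $x=0$, oddly in the Dirichlet case and
evenly in the Neumann case, and call the result $\tilde w$. Fix
$\chi\in C_c^\infty(\{|\Xi|<3\})$ equal to $1$ for $|\Xi|\le2$.

\begin{lemma}\label{lem:dir}
Let $w\in C^\infty(M)$ satisfy the boundary condition, with $\|w\|\le1$
and $\|Pw\|\le h$. Let $m(\Xi)$ be supported in $|\Xi|\le3$, with
$|\partial^\alpha m|\le C_\alpha\eps^{-|\alpha|}$ and
$h^{1/4}\le\eps\le\frac12$. Put
\[
\B=\{\omega\in S^{n-1}:\ m(t\omega)\ne0\ \text{for some $t$ with}\
|t-1|\le\eps\}\,.
\]
Then, uniformly in $y\in M$,
\begin{equation}\label{est:dir}
|m(hD)\tilde w(0)|^2\le C\,h^{1-n}\bigl(|\B|+h^{\frac12}\eps^{-1}\bigr)\,.
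\end{equation}
If also $P^kw$ satisfies the boundary condition and $\|P^kw\|\le h$ for
$1\le k\le n+2$, then
\begin{equation}\label{est:high}
|(1-\chi)(hD)\tilde w(0)|\le C\,h^{1-\frac n2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Extend $g^{jk}$ evenly across $x=0$. The extension is Lipschitz, so that
$|g^{jk}-\delta^{jk}|\le C|X|$. By elliptic regularity $\tilde w$ is
bounded in the semiclassical space $H^2_h(\R^n)$, and
\begin{equation}\label{eqn:double}
h^2\partial_j(g^{jk}\partial_k\tilde w)+\tilde w=O_{L^2}(h)\,.
\end{equation}

We first localize. Let $\varrho=h^{1/2}$ and
$a=(\varrho^2+|X|^2)^{1/2}$. Then
\[
|\nabla a|\le1\,,\qquad \varrho^2a^{-3}I\le\nabla^2a\le a^{-1}I\,,\qquad
|\nabla^3a|\le C/h\,.
\]
Pair \eqref{eqn:double} with
$\nabla a\cdot\nabla\tilde w+\frac12(\Delta_0a)\tilde w$, where
$\Delta_0$ is the flat Laplacian. This function has norm $O(1/h)$.
Taking real parts and integrating by parts, we obtain
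\begin{multline*}
h^2\operatorname{Re}\int\Bigl(
g^{jk}\,\partial_j\partial_la\;\partial_k\tilde w\,
\partial_l\overline{\tilde w}
-\tfrac12(\nabla a\cdot\nabla g^{jk})\,\partial_j\tilde w\,
\partial_k\overline{\tilde w}\\
+\tfrac12g^{jk}\,\partial_j(\Delta_0a)\,\partial_k\tilde w\;
\overline{\tilde w}\Bigr)\,dX=O(1)\,.
\end{multline*}
The second and third terms contribute $O(1)$, and so does replacing
$g^{jk}$ by $\delta^{jk}$ in the first. Hence
$\int_{|X|<4\varrho}|h\nabla\tilde w|^2\le C\varrho$. Next pair
\eqref{eqn:double} with $\tilde w$ times a cutoff at scale $\varrho$.
Since $h/\varrho=\varrho$, this gives
$\int_{|X|<3\varrho}|\tilde w|^2\le C\varrho$. Interior elliptic
estimates for \eqref{eqn:double} then give
$\int_{|X|<2\varrho}|h^2\nabla^2\tilde w|^2\le C\varrho$.

We now rescale. Take $\phi\in C_c^\infty(\{|X|<2\})$ equal to $1$ for
$|X|\le1$, and put
$W(X)=\varrho^{(n-1)/2}\phi(X)\,\tilde w(\varrho X)$. The new
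semiclassical parameter is $h/\varrho=\varrho$, and the rescaled
coefficients differ from $\delta^{jk}$ by $O(\varrho)$ on $\supp\phi$.
The bounds just proved therefore give
\[
\|W\|\le C\,,\qquad \|(\varrho^2\Delta_0+1)W\|\le C\varrho\,.
\]
By Cauchy--Schwarz on the Fourier transform side,
\[
|m(\varrho D)W(0)|^2\le C\varrho^{-n}\int
\frac{|m(\Xi)|^2\,d\Xi}{1+\varrho^{-2}(|\Xi|^2-1)^2}
\le C\varrho^{1-n}\bigl(|\B|+\varrho/\eps\bigr)\,.
\]
The kernel of $m(hD)$ decays rapidly at scale $h/\eps\le h^{3/4}$. So
$m(hD)\tilde w(0)$ equals $\varrho^{(1-n)/2}m(\varrho D)W(0)$ up to
$O(h^\infty)$, and \eqref{est:dir} follows.

Under the further hypothesis, elliptic regularity and Sobolev embedding
give $\|Pw\|_{L^\infty}\le Ch^{1-n/2}$, and
$\|h^j\nabla^jw\|_{L^\infty}\le Ch^{-n/2}$ for $j\le2$. Thus
\[
|(h^2\Delta_0+1)\tilde w(X)|\le Ch^{-n/2}(h+|X|)\,.
\]
The operator $(1-\chi)(hD)(h^2\Delta_0+1)^{-1}$ is convolution with
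$h^{-n}k(X/h)$, where $(1+|X|)k\in L^1$. This proves \eqref{est:high}.
\end{proof}

For the rest of this section $M$ is a dispersing billiard. By continuity
we may assume that $y$ and $y'$ are interior points, provided that all
constants are independent of them. Distinct obstacles in the universal
cover are at distance at least some $l_0\in(0,1]$. So successive
reflections are separated by a time at least $l_0$. We denote by
$\gamma_\omega$ the billiard trajectory with initial direction
$\omega\in S^*_yM$, by $t_j$ its reflection times, and by $\theta_j$ the
value of $|\xi|$ at time $t_j$.

\begin{lemma}\label{lem:dyn}
There is $C_0\ge1$ with the following property. For $T\ge1$ and small
$\delta>0$ there is a set $\G\subset S^*_yM$ with
\[
|S^*_yM\setminus\G|\le C\,e^{C_0T}\delta^{\frac1{4n}}\,,
\]
such that for $\omega\in\G$:
\begin{enumerate}
\item[(i)] $x+|\xi|>\delta$ along $\gamma_\omega$ for $0\le t\le T$;
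\item[(ii)] $\prod_{t_j\le T}\theta_j\ge\delta^{C_0}$;
\item[(iii)] $d(\gamma_\omega(t),y')>\delta$ for $t_0/2\le t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let ${\mathcal U}$ be the open set of $(t,\omega)$ such that $0<t<T+3$,
the trajectory $\gamma_\omega$ meets $\partial M$ only transversally up
to time $t$, and $\gamma_\omega(t)\notin\partial M$. Let $J(t,\omega)$
be the Jacobian of the map $(t,\omega)\mapsto\gamma_\omega(t)$ on
${\mathcal U}$.

We claim that this map is at most $e^{CT}$ to one. (See \cite{BFK} for
much more general counting results.) Lift to the universal cover, and
fix two endpoints $p_0,p_{k+1}$ and a sequence of obstacles
$O_1,\dots,O_k$. Since the curvature is nonpositive,
\[
F(p_1,\dots,p_k)=\sum_{j=0}^kd(p_j,p_{j+1})
\]
is a convex function. At the reflection points of a trajectory we have
$\nabla_{p_j}F=-2\theta_j\nu_j$, where $\nu_j$ is the outward normal of
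$O_j$. By strict convexity of the $O_j$, the derivative of $F$ along the
geodesic towards any other point of $\prod O_j$ is positive. So the
trajectory is the unique minimizer of $F$ on $\prod O_j$, and it is
determined by the data we fixed. To count the possible data, round each
flight time up to an integer $n_j$. Then $\sum n_j\le CT$, so there are
at most $2^{CT}$ sequences $(n_j)$. Given $n_j$, there are at most
$e^{Cn_j}$ choices for the next obstacle, or for the lift of the
endpoint. The claim follows, and the area formula gives
\begin{equation}\label{est:area}
\int_{\{(t,\omega)\in{\mathcal U}\,:\,\gamma_\omega(t)\in A\}}
J\,dt\,d\omega\le e^{CT}\Vol(A)\,,\qquad A\subset M\,.
\end{equation}

Next we bound $J$ from below, by the classical argument of Sinai
\cite{Si,SC}. The function $J$ is continuous across reflections, and
$\partial_t\log J=\operatorname{tr}S$, where $S$ is the second
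fundamental form of the wave front. Between reflections $\dot S\ge-S^2$,
because the curvature is nonpositive. At a reflection $S$ increases by
$2\theta_jV^*{\rm II}\,V$. Here ${\rm II}>0$ is the second fundamental
form of the obstacle, and $V$ is the projection along the ray onto its
tangent plane, so that $\|V\|=1/\theta_j$. It follows first that
$S\ge t^{-1}I$. It also follows that at time $t_j+\tau$ the largest
eigenvalue of $S$ is at least $(\tau+C\theta_j)^{-1}$. Integrating, we
get
\begin{equation}\label{est:J}
J(t,\omega)\ge t^{n-1}\,,\qquad
J(t_j+l_0,\omega)\ge c\,\theta_j^{-1}J(t_j,\omega)\,,
\end{equation}
and $J$ increases with $t$.

We remove three sets of directions. The first consists of those $\omega$
for which $x+|\xi|\le\delta$ at some time in $[0,T+2]$. Let $t^*$ be the
first such time, and put $\tau_1=\delta^{1/(4n)}$. In the collar
$\dot x=\xi$, and $|\xi|$ is a Lipschitz function of $t$, also across
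reflections. If $t^*\le\tau_1$, then $|\xi|\le C\tau_1$ initially, and
such directions have measure $O(\tau_1)$. If $t^*>\tau_1$, then
$x\le C\delta$ for $t^*-\delta^{1/2}\le t\le t^*$. By \eqref{est:area}
with $A=\{x\le C\delta\}$ and \eqref{est:J}, such directions have
measure at most
\[
Ce^{CT}\delta\cdot\delta^{-\frac12}\tau_1^{1-n}\le
Ce^{CT}\delta^{\frac14}\,.
\]

Among the remaining directions, we remove those with
$\prod_{1<t_j\le T}\theta_j<\delta$. For these, \eqref{est:J} gives
$J\ge e^{-CT}\delta^{-1}$ when $T+1\le t\le T+2$. By \eqref{est:area}
with $A=M$ they have measure at most $e^{CT}\delta$. Only boundedly many
reflections occur up to time $1$, and each has $\theta_j>\delta$. So
(ii) holds for the directions that are left.

Finally we remove the directions violating (iii). Their trajectories
spend a time at least $\delta$ in the ball of radius $2\delta$ about
$y'$, during which $J\ge c$. They have measure at most
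$Ce^{CT}\delta^{n-1}$.
\end{proof}

We now fix
\[
\delta=h^\eta\,,\qquad T=\frac{\log(1/\delta)}{8nC_0}\,,\qquad
\text{so that}\quad|S^*_yM\setminus\G|\le C\delta^{\frac1{8n}}\,.
\]
The number $\eta>0$ will be chosen at the end. {\em The constants $C$ in
the powers $\delta^{-C}$ below do not depend on $\eta$.} Estimating the
$O(h)$ remainders of the calculus takes a number of derivatives of the
symbols that depends only on $n$. We call a function {\em controlled} if
its derivatives of each order $k$ are $O(\delta^{-C_k})$.

Let $\Phi^t$ be the billiard flow on $S^*M$. Along a trajectory starting
in $\G$, it is a composition of $O(T)$ short time maps, each involving
at most one reflection. Those without a reflection have bounded
derivatives. For a reflection with angle $\theta_j$, the implicit
function theorem shows that the reflection time and the map are smooth
on a neighborhood of radius $c\theta_j^2$, with $C^k$ norms
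$O(\theta_j^{-C_k})$. We apply repeatedly the inequality
\[
\|f\circ f_1\|_{C^k}\le C_k\|f\|_{C^k}(1+\|f_1\|_{C^k})^k\,,
\]
with $f_1$ a single step. By (ii), and since $e^T\le1/\delta$, all the
partial compositions and their inverses are controlled. Together with
(i), this shows that there is a constant $C_1$ for which the following
holds on the time interval $[0,T-1]$.

\begin{quote}
$(*)$\quad Trajectories starting within $\delta^{C_1}$ of $\G$ have no
additional reflections, and satisfy (i) and (iii) with $\delta/2$ in
place of $\delta$. Along them, the reflection times and the smooth
branches of the flow are controlled.
\end{quote}

Put $\eps=\delta^{C_1+2}$. Let ${\mathcal W}\subset S^*M$ be the
$\delta^{C_1}$ neighborhood of $\{(y,-\omega):\omega\in\G\}$, so that
$(*)$ applies to the backward flow from ${\mathcal W}$. We call an
operator $B$ {\em adapted} if its symbol is controlled, the restriction
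of the symbol to $S^*M$ is supported in ${\mathcal W}$, and $B$ has one
of the following two forms:
\begin{enumerate}
\item[(a)] $B$ is a pseudodifferential operator whose symbol is
compactly supported in $x\ge\eps/2$;
\item[(b)] $B=b_0^w+b_1^whD_x$, where $b_0,b_1$ are tangential symbols
compactly supported in $\{x\le\delta/8,\ r<0\}$, and $b_1=0$ for
$x\le\eps$.
\end{enumerate}
The next lemma is a quantitative form of the invariance of defect
measures under transversal reflection; compare \cite{GL,ZZ}.

\begin{lemma}\label{lem:trans}
If $B$ is adapted, $\psi$ has scale $\eps$, and $t_0\le s\le T-3$, then
\[
\|Bv_\psi(s)\|\le h^{\frac12}\delta^{-C}\,.
\]
\end{lemma}

\begin{proof}
Write $v=v_\psi(t)$, and write $\approx$ for equality up to
$O(h\delta^{-C})$. By \eqref{eqn:v} and \eqref{est:v}, $v$ is bounded in
$H_h^2(M)$, and in $L^2$
\begin{equation}\label{eqn:schr}
Pv\approx0\,,\qquad \partial_tv\approx(2ih)^{-1}Pv\,.
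\end{equation}

We first quantize controlled functions $b\in C^\infty(S^*M)$ that are
supported in $x+|\xi|\ge\delta/2$. Take a controlled cutoff $\chi_1(x)$
equal to $1$ for $x\le\delta/8$ and to $0$ for $x\ge\delta/4$. On the
support of $\chi_1b$ we have $|\xi|\ge\delta/4$. Separating the parts
even and odd in $\xi=\pm\sqrt{-r}$, we can write
$\chi_1b=a_0+a_1\xi$ on $S^*M$. Here $a_0,a_1$ are controlled tangential
symbols supported in $-r\ge\delta^2/16$. Extend $(1-\chi_1)b$ to a
controlled, compactly supported symbol $a_2$, by homogeneity and a
cutoff near $S^*M$. Put
\[
\Op(b)=a_0^w+a_1^whD_x+a_2^w\,.
\]

Consider a controlled symbol of this shape which is supported in
$x\ge\eps/4$ and vanishes on $S^*M$. It is $p$ times a controlled
symbol, so by \eqref{eqn:schr} its quantization sends $v$ to
$\approx0$. Thus, away from the boundary, tangential and interior
quantizations of the same function on $S^*M$ agree on $v$. In the collar
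we have
\begin{equation}\label{eqn:Hp}
H_p(a_0+a_1\xi)=\bigl(H_ra_0-2r\,\partial_xa_1-a_1\partial_xr\bigr)
+\bigl(2\partial_xa_0+H_ra_1\bigr)\xi+2p\,\partial_xa_1\,,
\end{equation}
where $H_r$ acts in $(z,\zeta)$. Let $H=\frac12H_p$ be the generator of
the geodesic flow on $S^*M$. The last term of \eqref{eqn:Hp} contributes
a multiple of $Pv$. The terms containing $H\chi_1$ from the two
quantizations cancel, by the preceding remark. Hence
\begin{equation}\label{eqn:comm}
\frac i{2h}\,[P,\Op(b)]v\approx\Op(Hb)v\,.
\end{equation}

Suppose that $b$ and $Hb$ are both even in $\xi$ at $x=0$. Then $a_1=0$
at $x=0$, and by \eqref{eqn:Hp} also $\partial_xa_0=0$ there. So
$\Op(b)v$ satisfies the same boundary condition as $v$, whether
Dirichlet or Neumann, and $P$ may be moved across the inner product. For
a controlled family $b_t$ of such functions, \eqref{eqn:schr} and
\eqref{eqn:comm} give
\begin{equation}\label{eqn:egorov}
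\frac d{dt}\langle\Op(b_t)v,v\rangle\approx
\langle\Op(\partial_tb_t+Hb_t)v,v\rangle\,.
\end{equation}

Let $f$ be the restriction to $S^*M$ of the squared modulus of the
symbol of $B$. It is even in $\xi$ at $x=0$, and
$\|Bv\|^2\approx\langle\Op(f)v,v\rangle$. In case (b) this follows on
using $Pv\approx0$ to eliminate $(hD_x)^2v$. Take a fixed bump function
$\varphi\ge0$, supported in $|t-s|<t_0/2$ and equal to $1$ near $s$.
Define
\[
b_t=\int_t^\infty\varphi(t')\,f\circ\Phi^{t'-t}\,dt'\,,\qquad t\ge0\,.
\]
Here $f\circ\Phi^{\tau}$ is supported in $\Phi^{-\tau}(\supp f)$, where
$(*)$ applies. Splitting the integral at the reflection times shows that
$b_t$ is smooth up to the boundary of $S^*M$ and controlled. It is
supported in $x+|\xi|\ge\delta/2$, and
\[
\partial_tb_t+Hb_t=-\varphi(t)f\,.
\]
By its definition $b_t$ is even in $\xi$ at $x=0$. By the last equation
so is $Hb_t$. Therefore \eqref{eqn:egorov} applies.

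We have $b_t=0$ for $t\ge s+1$. By $(*)$, the function $b_t$ at $t=0$ is
supported over points at distance at least $\delta/2$ from $y'$. By
finite speed of propagation, $v_\psi(0)$ is supported within $\eps$ of
$y'$. So the pairing $\langle\Op(b_t)v,v\rangle$ is $\approx0$ at $t=0$.
Integrating \eqref{eqn:egorov} over $0\le t\le s+1$ now gives
\[
\int\varphi(t)\,\|Bv_\psi(t)\|^2\,dt\le h\delta^{-C}\,.
\]
The same bound holds for $\partial_tv_\psi=-v_{\psi'}$. The lemma
follows by Sobolev embedding in $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Let $t_0\le s\le T-4$, and put $w=v_\psi(s)$. By \eqref{est:v}, a fixed
multiple of $w$ satisfies all the hypotheses of Lemma \ref{lem:dir}. We
take $\eta$ so small that $\eps\ge h^{1/4}$. Fix
$\phi_0\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. We choose a
multiplier $m$, with $|\partial^\alpha m|\le C_\alpha\eps^{-|\alpha|}$,
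and an operator $B$, according to the distance from $y$ to the boundary.

\medskip

\noindent{\bf Case 1:} $d(y,\partial M)>\eps$. Let $m(\Xi)$ equal $1$
within $2\eps$ of $-\G$ and vanish at distance more than $3\eps$ from
it. Let $B=\phi_0(4|X|/\eps)\,m(hD)$. This is adapted, of type (a).

\medskip

\noindent{\bf Case 2:} $d(y,\partial M)\le\eps$. Let $\G'$ be the set of
$\zeta$ such that both unit covectors $(\pm\xi,\zeta)$ at $y$ belong to
$-\G$. Let $m(\zeta)$ equal $1$ within $2\eps$ of $\G'$ and vanish at
distance more than $3\eps$ from it. With $z=0$ at $y$, let
\[
B=\phi_0(x/2\eps)\,\phi_0(|z|/\eps)\,m(hD_z)\,.
\]
By (i) these covectors have $|\xi|\ge\delta/2$. So the points of $S^*M$
over the support of the symbol lie within $C\eps/\delta$ of $-\G$, and
$B$ is adapted, of type (b). It preserves the boundary condition and
commutes with the extension across $x=0$.

\medskip

In both cases we write
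\begin{equation}\label{eqn:split}
w(y)=(1-\chi)(hD)\tilde w(0)+\bigl(\chi(1-m)\bigr)(hD)\tilde w(0)
+(\chi m)(hD)\tilde w(0)\,.
\end{equation}
The first term is $O(h^{1-n/2})$, by \eqref{est:high}. For the second
multiplier, the set $\B$ has measure at most $2|S^*_yM\setminus\G|$. By
\eqref{est:dir} the second term is therefore at most
\[
C\,h^{\frac{1-n}2}\bigl(\delta^{\frac1{8n}}+h^{\frac14}\bigr)^{\frac12}\,.
\]

For the third term, a partition of unity in time writes $w$ as a sum of
$O(1/\eps)$ functions $v=v_{\psi_i}(s_i)$, where $\psi_i$ has scale
$\eps$ and $t_0\le s_i\le T-3$. The spatial cutoff in $B$ equals $1$ on
a ball of radius $\eps/4$ about $y$. Hence
\[
(\chi m)(hD)\tilde v(0)=\chi(hD)\widetilde{Bv}(0)+O(h^\infty)\,.
\]
Now $h^{-1}[P,B]$ is an adapted operator, up to an error
$O(h\delta^{-C})$ from $H^2_h$ to $L^2$. Also, by \eqref{eqn:v},
$h^{-1}Pv$ is a combination of $v_{\psi_i'}(s_i)$ and
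$hv_{\psi_i''}(s_i)$. Lemma \ref{lem:trans} thus gives
\[
\|Bv\|+h^{-1}\|PBv\|\le h^{\frac12}\delta^{-C}\,.
\]
We apply \eqref{est:dir} to $Bv$, with multiplier $\chi$, and sum over
the pieces. The third term of \eqref{eqn:split} is then at most
$h^{(1-n)/2}\,h^{1/2}\delta^{-C}$.

We finally fix $\eta$ so that $\delta^{-C}\le h^{-1/4}$ in this last
bound. The proposition follows with $\beta=\eta/(16n)$ and any
$c<\eta/(8nC_0)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We use two facts from \cite{MS}; see also \cite[Chapter 24]{Ho}. First,
for a solution of the wave equation with homogeneous Dirichlet or
Neumann condition, the boundary wave front set is a union of maximally
extended generalized bicharacteristics. Second, on a compact time
interval, every sequence of generalized geodesics has a subsequence
converging to a generalized geodesic.

Use \eqref{eqn:window} on the diagonal, with $T$ large and fixed. The
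piece supported in $|t|\le2$ is estimated by \eqref{est:unit}, and we
obtain
\begin{equation}\label{est:fixedT}
\sum_{\lambda\le\lambda_j\le\lambda+1/T}e_j(y)^2\le
\frac CT\,\lambda^{n-1}+h^{\frac{1-n}2}|w(y)|\,.
\end{equation}
Here $w=v_\psi(0)$, with $y'=y$ and with a function
$\psi\in C_c^\infty([1,T])$ that depends only on $T$. The constant $C$
is independent of $T$, and we fix $T$ so that $C/T\le\kappa/2$. A
multiple of $w$, depending on $T$, satisfies the hypotheses of Lemma
\ref{lem:dir}.

Let $E\subset S^*_{y_0}M$ consist of those $\omega$ for which some
generalized geodesic through $(y_0,\omega)$ at time $0$ is at $y_0$ at a
time $t$ with $1\le|t|\le T$. If $y_0\in\partial M$, we add to $E$ the
directions tangent to the boundary. The set $E$ is symmetric under
$\omega\mapsto-\omega$, and it is closed, by the compactness property
above. It has measure zero by hypothesis.

Given $\kappa'>0$, choose an even multiplier $m\in C_c^\infty$,
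independent of $h$, as follows. If $y_0$ is an interior point, then
$m=m(\Xi)$ is supported near the unit sphere and away from the cone over
$E$. If $y_0\in\partial M$, then $m=m(\zeta)$ is supported in
$|\zeta|<1$ and away from the projection of $E$. In both cases we
arrange that $m=1$ near a compact subset of $S^*_{y_0}M$ whose
complement has measure less than $\kappa'$.

For $y$ close to $y_0$ we use \eqref{eqn:split}, keeping the multiplier
$m$ in the coordinates fixed at $y_0$. By Lemma \ref{lem:dir}, with a
small fixed $\eps$, the first two terms are at most
\[
C_T\,h^{\frac{1-n}2}\bigl(\sqrt{\kappa'}+o(1)\bigr)\,.
\]

For the third term we use compactness again. There is a closed
neighborhood $U'$ of $y_0$ such that no generalized geodesic which
starts over $U'$ with direction in $\supp m$ lies over $U'$ at a time
$t$ with $1\le|t|\le T$. Let $\mu$ be a finite measure supported in
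$U'$. Every bicharacteristic in the boundary wave front set of
$\cos(t\sqrt{-\Delta})\mu$ lies over $U'$ at $t=0$. So that set contains
no point over $[1,T]\times U'$ with direction in $\supp m$. It follows
that, for a cutoff $\phi$ supported in the interior of $U'$ relative to
$M$,
\[
\phi\,m(hD)\int\psi(t)\,e^{it/h}\cos(t\sqrt{-\Delta})\mu\,dt
=O_{L^\infty}(h^\infty)\,,
\]
where the chart cutoff is understood. By the uniform boundedness
principle this holds uniformly over measures of mass at most $1$. Take
$\mu=\delta_y$ and $\phi=1$ near $y_0$. Then the third term of
\eqref{eqn:split} is $O(h^\infty)$, uniformly for $y$ in a smaller
neighborhood $U$ of $y_0$. Choosing $\kappa'$ small in terms of $\kappa$
and $C_T$, we deduce the first assertion from \eqref{est:fixedT}.

For the second assertion, cover $K$ by finitely many such neighborhoods.
Elliptic estimates up to the boundary, rescaled to balls of radius
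$1/\lambda_j$, bound $\lambda_j^{-1}|\nabla e_j(y)|$ by a constant times
the supremum of $|e_j|$ on the ball about $y$. \qed

\section{An example with convex boundary}

Let $\Omega\subset\R^n$ be a bounded convex domain with real analytic
boundary and positive definite second fundamental form. We show that
${\mathcal L}_{y}$ has measure zero at every $y\in\partial\Omega$.
Theorem \ref{thm2} then gives
\[
\|e_j\|_{L^\infty(\partial\Omega)}=o(\lambda_j^{\frac{n-1}2})
\quad\text{(Neumann)}\,,\qquad
\|\partial_\nu e_j\|_{L^\infty(\partial\Omega)}=o(\lambda_j^{\frac{n+1}2})
\quad\text{(Dirichlet)}\,.
\]

Since the boundary is strictly convex, a generalized geodesic that meets
the glancing set stays in the boundary \cite[\S 24.3]{Ho}. A trajectory
leaving $y$ transversally therefore has only transversal reflections,
finitely many in bounded time. It can return to $y$ only at one of them.

Let $y_k(\omega)$ be the $k$th reflection point. The function
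$|y_k(\omega)-y|^2$ is real analytic on the open hemisphere of inward
directions, which is connected. If $\omega$ is close enough to the
tangent plane, then the first $k$ chords all make acute angles with
$\omega$, and so $y_k(\omega)\ne y$. The function is thus not
identically zero, and its zero set has measure zero. Taking the union
over $k$ proves the claim.

The hypothesis on loops cannot be omitted from Theorem \ref{thm2}. In
the ball every trajectory from the center returns to it, and the radial
eigenfunctions have size $\lambda_j^{(n-1)/2}$ there. For a boundary
point, take the hemisphere. Zonal harmonics with pole on the equator are
Neumann eigenfunctions, and they have size $\lambda_j^{(n-1)/2}$ at that
pole.

\end{document}
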